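# Coassociative Submanifolds with Prescribed Fundamental Group in a Compact $G_2$-Manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is a compact, simply connected 7-manifold with a one-parameter family of metrics of holonomy $G_2$ such that every finitely presented group is, for all small values of the parameter, the fundamental group of a closed, embedded coassociative submanifold. In the same family, a single homology class can contain arbitrarily many embedded coassociative submanifolds that are homeomorphic but pairwise not diffeomorphic.

Both results come from carrying out fibre sums along tori within coassociative geometry.

## 0. Introduction

### 0.0. The problem

Let $(M,\phi)$ be a $G_2$-manifold. A 4-dimensional submanifold $L\subset M$ is *coassociative* if $\phi|_L=0$. It is then calibrated by $*\phi$, so, when closed, it minimizes volume in its homology class [HL].

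Bryant [Br] raised the question of what restrictions this places on the intrinsic geometry of $L$. He showed that there are few if $M$ may be incomplete: every closed, oriented, real analytic Riemannian 4-manifold with trivial $\Lambda^2_+$ is coassociative in some germ of a $G_2$-manifold. When $M$ is compact, the pairs $(M,L)$ form countably many finite-dimensional families. The metric can no longer be prescribed, and the question becomes one about the topology of $L$.

In this article I work in one of Joyce's compact 7-manifolds $M$, with its torsion-free structures $\tilde\phi_\delta$ of holonomy $G_2$, and prove the following.

* **Every finitely presented group is the fundamental group of a closed, embedded coassociative submanifold of $(M,\tilde\phi_\delta)$, for all sufficiently small $\delta$** (Theorem 3).
* **For every large $m$ and all sufficiently small $\delta$, one homology class of $M$ contains at least $(cm)^m$ embedded coassociative submanifolds that are homeomorphic to the elliptic surface $E(14m-2)$ and pairwise not diffeomorphic** (Theorem 4). Here $c>0$ is an absolute constant.

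The submanifolds are assembled from copies of $T^4$, K3 and $T^2\times S^2$ that meet along 2-tori. The pieces have to meet in more tori than one wants, and smoothing all of the intersections would change the fundamental group. The gluing theorem of §1 smooths a chosen set of intersections and pulls the others apart. In §2 the result is transferred from a flat orbifold to its resolution.

### 0.1. Earlier work

Closed coassociative submanifolds of compact $G_2$-manifolds have been found as fixed loci of involutions [Jo1, Jo2], as torus and K3 fibres [Gd, Ko], and inside the resolved singular set of Joyce's orbifolds [Gu]. I know of no earlier construction of arbitrary fundamental groups or exotic families among them.

Theorem 3 is the coassociative counterpart of Gompf's theorem on symplectic 4-manifolds [Go], and the idea of killing loops by fibre sum with elliptic surfaces is his. The manifolds of Theorem 4 are of the kind studied by Gompf and Mrowka [GM] and by McMullen and Taubes [McT].

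The general scheme of §1 is the usual one for special Lagrangian gluing [Jo3, Le]. Smoothing along a circle of intersection was considered by Salur [Sa], whose results are not used here. The linear theory of §2 is a uniform version of McLean's [Mc], proved by a blow-up argument of the kind used in [Wa].

### 0.2. The ambient manifold

*0.2.1. The orbifold.* Let $T^6=\mathbb C^3/\mathbb Z[i]^3$ have coordinates $x_j+iy_j$, with indices taken modulo 3. Let $J$, $\omega$ and $\Upsilon$ be its standard complex structure, Kähler form and holomorphic volume form. On $T^7=T^6\times\mathbb R/\mathbb Z$, with last coordinate $\theta$, put
$$\phi_0=d\theta\wedge\omega+\operatorname{Im}\Upsilon .$$
Then $N\times S^1$ is coassociative exactly when $N^3\subset T^6$ is special Lagrangian, that is, when $\omega|_N=\operatorname{Im}\Upsilon|_N=0$.

Define $\gamma_j$ by
$$x_j\mapsto-x_j,\qquad y_{j+1}\mapsto-y_{j+1},\qquad y_{j+2}\mapsto\tfrac12-y_{j+2},\qquad\theta\mapsto-\theta,$$
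the other coordinates being fixed. The $\gamma_j$ preserve $\phi_0$, act antiholomorphically on $T^6$, and generate a group $\Gamma\cong\mathbb Z_2^3$.

Every other nontrivial element of $\Gamma$ translates some $y_l$ by $\frac12$, so it has no fixed points. The fixed set of $\gamma_j$ in $T^7$ consists of sixteen 3-tori, which are permuted freely by $\Gamma/\langle\gamma_j\rangle$. Thus $T^7/\Gamma$ is singular along twelve disjoint 3-tori, each modelled on $T^3\times\mathbb C^2/\pm1$.

*0.2.2. The resolution.* On a singular torus coming from $\gamma_j$, take coordinates $u^1=y_j$, $u^2=x_{j+1}$, $u^3=x_{j+2}$. Near this torus,
$$\phi_0=du^{123}-\sum du^i\wedge\omega_i,$$
with $(\omega_i)$ a flat hyperkähler triple. Let $X$ be an Eguchi–Hanson space asymptotic to this triple, chosen so that $\omega_2$ and $\omega_3$ have integral zero on the exceptional sphere.

Gluing in $T^3\times X$, with $X$ scaled by $\delta$, gives a manifold $M$ with a closed $G_2$-structure $\phi_\delta$. Let $r$ be the distance to the singular set. Near that set, $\phi_\delta$ has the form above with closed forms $\omega_i$. They are the scaled Eguchi–Hanson forms on a fixed tube $r\le r_0$, and the flat forms outside a slightly larger tube. For $r\ge\delta$, one has $|\nabla^k(\phi_\delta-\phi_0)|\le C_k\delta^4r^{-4-k}$.

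**Theorem** (Joyce [Jo1]; for the Hölder estimate, Walpuski [Wa, §4]). *For small $\delta$ there is a torsion-free $G_2$-structure $\tilde\phi_\delta$, cohomologous to $\phi_\delta$, with*
$$\|\tilde\phi_\delta-\phi_\delta\|_{0,0}\le C\delta^{1/2}.\tag{1}$$

The norm is that of §0.4, with $\rho=\delta+r$.

The deck group of $\mathbb R^7\to T^7/\Gamma$ is generated by lifts of the $\gamma_j$ that have fixed points. Hence $T^7/\Gamma$ and $M$ are simply connected, and $\tilde\phi_\delta$ has holonomy exactly $G_2$ [Jo2, Proposition 10.2.2].

### 0.3. Sheets and rods

*0.3.1. Sheets.* A *sheet* is a special Lagrangian subtorus of $T^6$ of one of four types.

* Type $0$: the coordinates $y_1,y_2,y_3$ are constant.
* Type $j$, for $j=1,2,3$: the coordinates $y_j,x_{j+1},x_{j+2}$ are constant.

The involution $\gamma_j$ preserves every sheet of type $j$ and acts on it with derivative $-1$.

Distinct sheets of the same type are disjoint. For two sheets of different types, exactly one coordinate is constant on both, and they meet exactly when its two values agree. Their intersection is then a circle of length 1 parallel to a coordinate axis, called a *rod*. Each coordinate circle in a sheet lies in exactly one other sheet.

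*0.3.2. Necks.* Near a rod $R=S\cap S'$, choose unitary coordinates $(s+i\sigma,\ a+ia',\ b+ib')$ so that $(s,a,b)$ are coordinates on $S$ and $(s,a',b')$ are coordinates on $S'$. Put $z=a+ib$ and $w=a'-ib'$.

The *graph* of a 1-form $\xi$ on a sheet is the displacement of the sheet by $J\xi^\sharp$. For $t\in\mathbb C^*$, the neck
$$zw=t,\qquad\sigma=0$$
is special Lagrangian. It is the graph of $\operatorname{Re}(t\,dz/z)$ over $S$ and the graph of $-\operatorname{Re}(t\,dw/w)$ over $S'$.

*0.3.3. Balanced configurations.* A *configuration* is a finite set of sheets, no three through a point, with each rod labelled *active* or *passive*.

Suppose that each sheet $S$ carries a closed and coclosed 1-form $\xi_S$, smooth away from its active rods. The *gap* of a rod $S\cap S'$ is the function $\xi_S(\partial_s)-\xi_{S'}(\partial_s)$ along it. The configuration is *balanced* if the following conditions hold.

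* **(B1)** Each active rod has a *residue* $t\neq0$ such that $\xi_S-\operatorname{Re}(t\,dz/z)$ and $\xi_{S'}+\operatorname{Re}(t\,dw/w)$ extend smoothly across it.
* **(B2)** The gap of each active rod has integral zero.
* **(B3)** The gap of each passive rod is nowhere zero.

It is *$\Gamma$-invariant* if $\Gamma$ preserves the labelled configuration and permutes the fields $J\xi_S^\sharp$. The last condition says that $\gamma_j^*\xi=-\xi$.

*0.3.4. Prescribing residues.* The real parts of the residues on a sheet prescribe the distribution $d^*\xi$, and the imaginary parts prescribe the current $d\xi$. By Hodge theory, $\xi$ exists if the first has integral zero and the second has cohomology class zero. For real residues, $\xi$ may be taken exact away from the rods.

Suppose that the sheet is preserved by $\gamma_j$ and that the poles are prescribed invariantly. The first condition is then automatic, because $d^*\xi$ is odd. On a sheet of type $j$, the second is automatic too, because $\gamma_j$ acts trivially on $H^2$. Averaging makes $\xi$ invariant. On a sheet of type $j$, adding any constant 1-form preserves invariance.

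### 0.4. Weighted norms

Each family of manifolds below has a scale function $\rho>0$. On the ball $B_p$ of radius $c\rho(p)$ about $p$, the function $\rho$ is comparable to $\rho(p)$, and rescaling by $\rho(p)^{-1}$ gives uniformly bounded geometry. Fix $\alpha\in(0,\frac12)$ and set
$$\|f\|_{k,\nu}=\sup_p\ \rho(p)^{-\nu}\Big(\sum_{i\le k}\rho(p)^i\sup_{B_p}|\nabla^if|+\rho(p)^{k+\alpha}[\nabla^kf]_{\alpha,B_p}\Big).$$
In §§1 and 2, pointwise $O(\cdot)$ estimates for the approximate solutions also hold for derivatives, each derivative costing a factor $\rho^{-1}$. Constants are independent of the gluing parameter.

## 1. Special Lagrangian Smoothing

**Theorem 1.** *Given a balanced configuration and a sufficiently small $\epsilon>0$, there is a closed, embedded special Lagrangian $N_\epsilon\subset T^6$ with the following properties. It is diffeomorphic to the manifold obtained from the disjoint union of the sheets by replacing neighbourhoods of the active rods with the necks $zw=\epsilon t$. Away from the active rods, it is the union of the graphs of 1-forms $\epsilon\xi_S+o(\epsilon)$, the error being measured in $C^1$. If the configuration is $\Gamma$-invariant, so is $N_\epsilon$.*

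*Proof.* Put $\lambda=-\log\epsilon$.

**The matching equation.** The residues must be allowed to vary along the rods. Let $q$ assign a smooth real function of mean zero to each active rod, and write $\tau=t+q$. On each sheet, add to $\xi_S$ the differential of the harmonic function whose singularities are $q(s)\log|z|$ on $S$ and $-q(s)\log|w|$ on $S'$. Near an active rod, the new forms are
$$
\begin{aligned}
&\operatorname{Re}(\tau\,dz/z)+\big(q'\log|z|+A(s)\big)\,ds+dE&&\text{on }S,\\
-&\operatorname{Re}(\tau\,dw/w)+\big(-q'\log|w|+A^*(s)\big)\,ds+dE^*&&\text{on }S',
\end{aligned}\tag{2}
$$
with $E=O(|z|)$ and $E^*=O(|w|)$.

To see this, subtract $q\log|z|$ from the harmonic function. The remainder has Laplacian $-q''\log|z|$ near the rod, so it and all of its $s$-derivatives are $C^{1,\alpha}$. Subtracting its restriction to the rod leaves a function bounded by $C|z|$, and scaled interior estimates bound the derivatives. The same argument shows that $A$ and $A^*$ are affine functions of $q$, continuous in $C^\infty$, whose means do not depend on $q$.

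Now consider the Lagrangian neck
$$zw=\epsilon\tau(s),\qquad \sigma=\epsilon\big(q'\log|z|+A\big).\tag{3}$$
It is the graph of $\epsilon$ times the first form in (2), with $E$ omitted. Since $\log|z|=\log|\epsilon\tau|-\log|w|$, it is also the graph of $\epsilon$ times the second form, with $E^*$ omitted, provided that
$$e(q):=\lambda q'-\big(A-A^*+q'\log|t+q|\big)$$
vanishes.

The expression in parentheses has mean zero, by (B2) and because its last term is the derivative of a function of $q$. Let $\mathcal F(q)$ be its primitive of mean zero. Define $q_0=0$ and $q_{k+1}=\lambda^{-1}\mathcal F(q_k)$. By induction, $q_{k+1}-q_k=O(\lambda^{-k-1})$ in every $C^l$ norm. Taking $q=q_8$ gives
$$q=O(\lambda^{-1}),\qquad e(q)=\lambda(q_8-q_9)'=O(\lambda^{-8})$$
in every $C^l$ norm.

**The approximate solution.** Let $\hat e$ be the primitive of $e(q)$ of mean zero, and let $\kappa$ be a fixed radial cutoff equal to 1 near the rod. Add $\frac12d(\kappa\hat e)$ to the form on $S$ and subtract it from the form on $S'$. With the resulting $A$ and $A^*$, the matching is exact.

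Next, multiply $E$ by a radial cutoff that is $0$ for $|z|\le\epsilon^{1/4}$ and $1$ for $|z|\ge2\epsilon^{1/4}$. Do the same to $E^*$. The graphs of $\epsilon$ times these forms now join along the necks (3) to make a closed, immersed Lagrangian $N^0$.

Take $\rho$ equal to $(|z|^2+|w|^2)^{1/2}$ near the active rods and comparable to 1 elsewhere. Then $\rho\ge c\,\epsilon^{1/2}$. Write $\operatorname{Im}\Upsilon|_{N^0}=F_0\,dV$. I claim that
$$\|F_0\|_{0,-2}\le C\epsilon\lambda^{-8}.\tag{4}$$

Where $|z|,|w|\le\epsilon^{1/4}$, compare (3) with the special Lagrangian neck obtained by freezing $\tau$. The tangent planes differ by $O(\epsilon/\rho)$, so $\rho^2F_0=O(\epsilon^{5/4})$.

Elsewhere, $N^0$ is the graph of a form $\epsilon\xi$ with $\nabla\xi=O(\rho^{-2})$. On this graph, $\operatorname{Im}\Upsilon$ is $\epsilon\operatorname{div}\xi-\epsilon^3\det\nabla\xi$ times the flat volume form. The determinant contributes $O(\epsilon^2)$ to $\rho^2F_0$. The cutoff of $E$ contributes $O(\epsilon^{5/4})$, and the term $\kappa\hat e$ contributes $O(\epsilon\lambda^{-8})$. This proves (4).

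In particular, $|F_0|\le C\lambda^{-8}$, so $\operatorname{Re}\Upsilon$ orients $N^0$.

**The linear estimate.** Suppose that $f$ has integral zero on each component of $N^0$, and let $\psi$ be the solution of $\Delta\psi=f$ of mean zero. I claim that
$$\|\psi\|_{2,0}\le C\lambda^3\|f\|_{0,-2}.\tag{5}$$
Work on one component, and suppose that $\|f\|_{0,-2}=1$.

On a tube $\rho\le\rho_0$ about an active rod, put $h=\log(|z|/\sqrt\epsilon)$ on the half over $S$ and $h=\log(\sqrt\epsilon\,|\tau|/|w|)$ on the half over $S'$. The two definitions agree on (3), and $|h|\le C\lambda$. With $\vartheta$ the angle around the neck, the metric is uniformly equivalent to $\rho^2(dh^2+d\vartheta^2)+ds^2$.

Apply the Cauchy–Schwarz inequality along the $h$-lines, and the usual Poincaré inequality on the fixed pieces between the tubes. This gives, after subtracting a constant from $\psi$,
$$\int\rho^{-2}\le C\lambda,\qquad\int\rho^{-2}\psi^2\le C\lambda^2\int|d\psi|^2 .$$
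Since $\int|d\psi|^2\le\int\rho^{-2}|\psi|$, it follows that $\int\rho^{-2}\psi^2\le C\lambda^5$. Interior estimates then give $|\psi|\le C\lambda^{5/2}$ outside the tubes and on their boundaries.

The functions $\log|z|$ and $\log|w|$ are harmonic on the sheets and on the frozen necks. The comparisons used for (4), together with $q=O(\lambda^{-1})$, therefore give
$$\rho^2|\Delta h|\le C(\rho^2\lambda^{-1}+\epsilon^{1/2}).$$
Hence $\Delta(h^2)\ge c\rho^{-2}$ on the tubes, once $\rho_0$ is fixed small enough and $\epsilon$ is small. The maximum principle, applied to $\pm\psi+Ch^2$, gives $|\psi|\le C\lambda^{5/2}$ everywhere. Scaled Schauder estimates now prove (5).

**The perturbation.** Apply Moser's argument, with the fibrewise radial homotopy, to the map $(p,\xi)\mapsto p+J\xi^\sharp$. This produces a symplectic immersion $\Phi$ of $\{|\xi|<c\rho\}\subset T^*N^0$ into $T^6$ that agrees with the given map to first order along $N^0$. The construction is local and commutes with dilations, so its rescaled derivatives are uniformly bounded.

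Define $F(\psi)$ by $(\Phi\circ d\psi)^*\operatorname{Im}\Upsilon=F(\psi)\,dV$. Each component of $N^0$ is homologous to a sum of sheets, so $F(\psi)$ has integral zero on it. Moreover,
$$F(\psi)=F_0+\operatorname{div}\big((1-F_0^2)^{1/2}\nabla\psi\big)+Q(\psi),$$
where $Q$ is a uniformly smooth function of $(\rho^{-1}d\psi,\nabla d\psi)$ that vanishes to second order. Thus, when $\|\psi_i\|_{2,0}\le c\epsilon$,
$$\|Q(\psi_1)-Q(\psi_2)\|_{0,-2}\le C\epsilon^{-1}\big(\|\psi_1\|_{2,0}+\|\psi_2\|_{2,0}\big)\|\psi_1-\psi_2\|_{2,0}.$$
The linear term differs from $\Delta$ by an operator of norm at most $C\lambda^{-8}$.

By (4) and (5), the map $\psi\mapsto-\Delta^{-1}\big(F(\psi)-\Delta\psi\big)$ is a contraction of the ball $\|\psi\|_{2,0}\le\epsilon\lambda^{-4}$. Its fixed point is smooth by elliptic regularity. It gives a special Lagrangian immersion $N_\epsilon$ with the stated topology and asymptotics.

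Every step is independent of the choice of adapted coordinates and is natural under holomorphic and antiholomorphic isometries. Since the fixed point is unique, an invariant configuration gives an invariant $N_\epsilon$.

**Embeddedness.** Near an active rod, $N_\epsilon$ is a $C^1$-small perturbation, at the scale $\rho$, of the embedded neck (3). Double points can therefore occur only within $O(\epsilon)$ of a passive rod. At such a point, the coordinate $\sigma$ would equal both $\epsilon\xi_S(\partial_s)+o(\epsilon)$ and $\epsilon\xi_{S'}(\partial_s)+o(\epsilon)$, at the same value of $s$. This contradicts (B3). $\square$

## 2. Coassociative Resolution

**Theorem 2.** *Let $\tilde L\subset T^7$ be a closed, embedded, $\Gamma$-invariant coassociative submanifold. Suppose that each component of its intersection with a fixed 3-torus is either a point or the graph of a real-valued function $u^1=h(u^2,u^3)$. Then, for small $\delta$, there is a closed, embedded coassociative submanifold of $(M,\tilde\phi_\delta)$ diffeomorphic to the manifold obtained from $L_0=\tilde L/\Gamma$ by replacing each isolated singular point with a sphere of self-intersection $-2$.*

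*Proof.* Call the images in $L_0$ of these points and graphs the *strata*. Along a 2-dimensional stratum, $\Gamma$ acts normally by rotation through $\pi$, so $L_0$ is a manifold there.

**The models.** At a point stratum, $\tilde L$ is tangent to $\{0\}\times\mathbb C^2$, and the model is $\{0\}\times X$.

Let $p$ be a point of a 2-dimensional stratum $\Sigma$, and let $n$ be the unit normal of $\Sigma\subset T^3$ with positive first component. The tangent space of $\tilde L$ is $T_p\Sigma\times\ell$. The coassociative condition says that $\ell$ is a complex line for the complex structure $I_n$.

The circle in $SU(2)$ that preserves $\ell$ acts triholomorphically on $X$. Its moment map $\mu:X\to\mathbb R^3$ is the Gibbons–Hawking projection. It sends the two fixed points to $\pm m$, where $m$ is a positive multiple of $(1,0,0)$ by the choice of periods of $X$. Orient the circle so that the flat moment map sends $\ell$ to the ray through $n$.

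The ray $m+[0,\infty)n$ misses $-m$, so
$$D_p=\mu^{-1}\big(m+[0,\infty)n\big)$$
is a smooth, embedded $I_n$-holomorphic plane that depends smoothly on $p$. Outside a compact set, it is a normal graph of size $O(r^{-1})$ over $\ell/\pm1$. The model is the coassociative submanifold $T_p\Sigma\times D_p$ of $\mathbb R^3\times X$.

**The approximate solution.** Near a stratum, $L_0$ is a normal graph of size $O(r^2)$ over $\{p\}\times\mathbb C^2/\pm1$ or over $\bigcup_{p\in\Sigma}\{p\}\times\ell/\pm1$. Define $L^\delta$ to be $L_0$ where $r\ge2\delta^{1/2}$, and to be $\{p\}\times\delta X$ or $\bigcup_p\{p\}\times\delta D_p$ where $r\le\delta^{1/2}$. In between, interpolate the two normal graphs with a cutoff. Both have slope $O(\delta^{1/2})$ there.

The manifold $L^\delta$ is embedded and has the required diffeomorphism type. Take $\rho=\delta+r$. Where $r\le2\delta^{1/2}$, the tangent planes of $L^\delta$ are within $O(\rho)$ of those of the models. Hence
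$$\|\phi_\delta|_{L^\delta}\|_{0,0}\le C\delta^{1/2}.\tag{6}$$

I claim that $\phi_\delta|_{L^\delta}$ is exact. Near the singular set, write the flat forms as $\omega_i=d\sigma_i$, and cut off the $\sigma_i$ so that they vanish on a small fixed tube. This turns $\phi_0$ into a cohomologous form $\phi^\flat$ that is also smooth on $M$, and
$$\phi_\delta-\phi^\flat=-\sum du^i\wedge\kappa_i,$$
with each $\kappa_i$ closed and compactly supported on $X$.

A class in $H^2_c(X)$ is determined by its integral over the exceptional sphere. Up to exact terms, I may therefore suppose that $\kappa_2=\kappa_3=0$ and that $\kappa_1$ is supported very near that sphere. On the part of $L^\delta$ near a stratum, $u^1$ is a real-valued function. So $du^1\wedge\kappa_1=d(u^1\kappa_1)$ is exact on $L^\delta$.

For the same reason, the term $du^{123}=d(u^1du^{23})$ of $\phi^\flat$ can be cut off near the strata, in the same way on $L^\delta$ and on $L_0$. What remains is a closed form supported where $L^\delta=L_0$. Its class on $L_0$ is that of $\phi_0$, which is zero. Pulling back by the collapsing map $L^\delta\to L_0$ proves the claim. By Joyce's theorem, $\tilde\phi_\delta|_{L^\delta}$ is exact as well.

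**The linear estimate.** For a normal field $v$ along $L^\delta$, put
$$Pv=d\big((v\lrcorner\,\phi_\delta)|_{L^\delta}\big).$$
Write $v=v'+v''$, where $v'$ is the $\mathbb R^3$-component of $v$ near the singular set, cut off at a fixed distance from it. Set
$$\|v\|=\sup|v'|+\|\nabla v'\|_{0,-1/4}+\|v''\|_{1,3/4}.$$

By (6), the forms $(v\lrcorner\,\phi_\delta)|_{L^\delta}$ make up a bundle close to $\Lambda^2_+$. It is thus the bundle of self-dual forms of some conformal structure. By Hodge theory, $P$ has injective symbol, maps onto the exact 3-forms, and has a kernel of dimension $b=b^+(L^\delta)=b^+(L_0)$.

The corresponding operator on $\tilde L$ has a $b$-dimensional space of $\Gamma$-invariant solutions. Choose a linear map $\pi(v)\in\mathbb R^b$, given by integration against fields supported away from the strata, that is an isomorphism on this space. I claim that, for small $\delta$,
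$$\|v\|\le C\big(\|Pv\|_{0,-1/4}+|\pi(v)|\big).\tag{7}$$

For $p$ near a stratum, let $v_p$ be the normal projection of the constant vector $v'(p)$. Elsewhere, let $v_p=0$. Near a stratum, the normal bundle is within $O(\rho)$ of $\mathbb R^3$, or of the sum of $\mathbb Rn$ and a plane tangent to $X$. Hence $\nabla v_p$, $v_p''/\rho$ and $Pv_p$ are $O(\sup|v|)$, and $|v'(p)-v_p'(p)|\le C\rho(p)\sup|v|$. Schauder estimates for $v-v_p$ give
$$\|v\|\le C\Big(\|Pv\|_{0,-1/4}+\sup|v|+\sup_p\ \rho(p)^{-3/4}\sup_{B_p}|v-v_p|\Big).\tag{8}$$

Suppose that (7) fails. Then there is a sequence with $\delta\to0$ and $\|v\|=1$, along which $\|Pv\|_{0,-1/4}$ and $\pi(v)$ tend to zero.

Away from the strata, a subsequence converges to a bounded solution. Its lift to $\tilde L$ is a weak solution across the fixed set, which has codimension at least 2, and so it is smooth. It vanishes because $\pi$ vanishes on it. Since $\rho^{-1/4}$ is integrable along paths leaving a stratum, it follows that $\sup|v|\to0$.

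By (8), there are points $p$, necessarily with $\rho(p)\to0$, at which $\rho(p)^{-3/4}\sup_{B_p}|v-v_p|$ is bounded below. Rescale by $\rho(p)^{-1}$. A subsequence of the fields $\rho(p)^{-3/4}(v-v_p)$ converges to a nonzero normal field $V$, either on one of the models or on the regular part of its asymptotic cone. It satisfies
$$V'(p)=0,\qquad|\nabla V'|\le C\rho^{-1/4},\qquad|V''|\le C\rho^{3/4}.$$
The restriction $\beta$ of $V\lrcorner\,\phi$ is closed and self-dual, hence harmonic. There are three cases.

*A cone.* Lift to $\mathbb R^4$. Then $\beta$ extends harmonically across the missing point or plane and has sublinear growth, so it is constant. The conditions above force $V=0$.

*The space $X$.* Here $V=V'$. Its components are harmonic functions, because the $\omega_i$ are parallel. Since $X$ is Ricci-flat, $|\nabla V'|^2$ is subharmonic. It tends to zero at infinity, so $V=0$.

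*The product $\mathbb R^2\times D$.* With coordinates $p^1,p^2$ on $\mathbb R^2$, write
$$\beta=f\,(dp^{12}+\mathrm{vol}_D)+dp^1\wedge\eta\pm dp^2\wedge{*\eta}.$$
The function $f$ corresponds to $V'$, and the 1-form $\eta$ along $D$ corresponds to $V''$. The function $f$ is harmonic, because the Kähler form is parallel. Its derivatives along $\mathbb R^2$ are bounded harmonic functions that tend to zero uniformly as $\rho\to\infty$. They vanish, by the maximum principle applied to a limit of translates.

The equation $d\beta=0$ now says that $\eta$ is closed and coclosed on each copy of $D$. That surface is conformally $\mathbb C$, with a coordinate $\zeta$ for which $|\zeta|\asymp\rho^2$ and $|d\zeta|\asymp\rho$ at infinity. Thus $f$ is constant, and hence zero. Also $\eta=\operatorname{Re}(g\,d\zeta)$, with $g$ entire and $|g|\le C\rho^{-1/4}$, so $\eta=0$.

Each case is a contradiction, which proves (7). It follows that $\pi$ is injective on $\ker P$, and so bijective by the dimension count. Thus $P$ has a right inverse $\mathcal G$ on exact forms that is bounded independently of $\delta$.

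**The perturbation.** Let $F(v)=\exp_v^*\tilde\phi_\delta$, where $\exp$ is taken in the metric of $\phi_\delta$. This is an exact 3-form on $L^\delta$.

Near the singular set, $\phi_\delta$ is invariant under translations of $T^3$. So $\exp_v^*\phi_\delta$ is a uniformly smooth function of $(\nabla v',\,v''/\rho,\,\nabla v'')$ there, and each of these is bounded by $C\rho^{-1/4}\|v\|$. With (1) and (6), this gives
$$\|F(v)-Pv\|_{0,-1/4}\le C\big(\delta^{1/2}+\delta^{-1/4}\|v\|^2\big)\qquad\text{when }\|v\|\le c\,\delta^{1/4}.$$

For $K$ large and $\delta$ small, the map $v\mapsto-\mathcal G\big(F(v)-Pv\big)$ therefore preserves the ball $\|v\|\le K\delta^{1/2}$. This ball is convex, and it is compact in $C^1$. The map is $C^1$-continuous on it: if $v_i\to v$, any limit of the images has the same values of $P$ and $\pi$ as the image of $v$. Schauder's theorem gives a fixed point, and there $F(v)=0$.

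For this $v$, the quantities $|v|$, $|\nabla v|$ and $|v''|/\rho$ are at most $C\delta^{1/4}$. Intrinsic and ambient distances between nearby points of $L^\delta$ are uniformly comparable, since this is true of $L_0$ and of the models. Hence $\exp_v$ is an embedding. Its image is a calibrated $C^{1,\alpha}$ submanifold, and so it is smooth. $\square$

Call a $\Gamma$-invariant balanced configuration *admissible* if every sheet of type $j\neq0$ has stabilizer $\langle\gamma_j\rangle$ and every rod has trivial stabilizer. The *block* of a sheet $S$ is the resolved quotient of $S\times S^1$ by its stabilizer. It is

* a Kummer K3 surface, if $S$ has type $j\ne0$;
* a 4-torus, if $S$ has type 0 and trivial stabilizer;
* $T^2\times S^2$, if $S$ has type 0 and stabilizer $\langle\gamma_j\rangle$. Here $S^2$ is the $(x_j,\theta)$-torus modulo $\pm1$.

**Corollary.** *Given an admissible configuration, take one block for each orbit of sheets and form their fibre sum along one torus $R\times S^1$ for each orbit of active rods, using the flat framings. For small $\delta$, the resulting 4-manifold is diffeomorphic to an embedded coassociative submanifold of $(M,\tilde\phi_\delta)$.*

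*Proof.* A sheet that contains a fixed point of $\gamma_j$ is preserved by $\gamma_j$, so the rods contain no fixed points. Near the fixed set, $N_\epsilon$ is therefore a small invariant graph over the sheets. Thus $\tilde L=N_\epsilon\times S^1$ satisfies the hypothesis of Theorem 2. $\square$

## 3. Realization of Groups

**Theorem 3.** *Let $G$ be a finitely presented group. For all sufficiently small $\delta$, there is a closed, connected, embedded coassociative submanifold $L\subset(M,\tilde\phi_\delta)$ with $\pi_1(L)\cong G$.*

*Proof.* I will first encode $G$ by a link in $T^3$, then build a balanced configuration around that link, and finally compute the fundamental group of the fibre sum.

**The link.** By adding generators for the identity, for inverses and for initial segments of relators, one can present $G$ with generators $g_1,\dots,g_m$ and $r\geq1$ relations, each of the form $g_w=g_vg_u$.

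For the $i$-th relation, choose two overlapping intervals $I_i,I_i'\subset(0,\frac12)$ of values of $x_1$, neither containing the other. Keep the intervals for different relations disjoint. In the $(x_1,x_2,x_3)$-torus, take horizontal tori $H_1,\dots,H_{4r}$ at increasing heights $x_3\in(0,\frac12)$. Place the following *horizontal circles* on them.

* On $H_{4i-3}$ and $H_{4i-1}$, place the two $x_2$-circles over the ends of $I_i$ and of $I_i'$, respectively.
* On each even-numbered torus other than $H_{4r}$, place one $x_1$-circle.
* On $H_{4r}$, place $m+1$ parallel $x_1$-circles, which cut it into annuli $A_0,\dots,A_m$.

The complement of these circles consists of $4r$ slabs $T^2\times(\text{interval})$ joined along annuli. Each slab is adjacent to both an $x_1$-circle and an $x_2$-circle. Killing the flat longitudes of the horizontal circles therefore amounts to killing the fundamental groups of the slabs. What remains is the fundamental group of the graph whose vertices are the slabs and whose edges are the annuli.

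Now add *vertical circles*, parallel to $x_3$, and kill them too. The first lies outside all the intervals and passes through $A_0$. Killing it leaves the free group on the edges $a_i$, $b_i$, $g_1,\dots,g_m$ that correspond to $I_i$, $I_i'$, $A_1,\dots,A_m$.

For the $i$-th relation, take three vertical circles: one over $I_i\smallsetminus I_i'$ through $A_u$, one over $I_i'\smallsetminus I_i$ through $A_v$, and one over $I_i\cap I_i'$ through $A_w$. They impose
$$a_ig_u=1,\qquad b_ig_v=1,\qquad a_ib_ig_w=1.$$
This eliminates $a_i$ and $b_i$ and leaves $g_w=g_vg_u$. Hence
$$G\cong\pi_1\big(T^3\smallsetminus\text{horizontal circles}\big)\big/\big\langle\!\big\langle\text{their longitudes, vertical circles}\big\rangle\!\big\rangle.\tag{9}$$

Small translations of the individual circles do not affect (9). I will assume that 1, the constant coordinates of the circles, and all the free position parameters chosen below are linearly independent over $\mathbb Q$.

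**Walls.** The following device opens gaps along passive rods. Let $(a,b,c)$ be the coordinates of a sheet in some order. Let $f(b)$ be a step function with nonzero jumps $f_i$ at points $b_i$, and choose offsets $a_i$. The *walls* for $f(b)\,da$ consist of the circles
$$\{a=a_i+\nu/n,\ b=b_i\},\qquad\nu=1,\dots,n.$$

On the $(a,b)$-torus, let $\Psi$ be a function whose Laplacian is the sum of the point masses $f_i/n$ at these points. Put
$$\xi=\Psi_b\,da-\Psi_a\,db+\Big(\int f\Big)\,da .$$
This form is closed and coclosed off the walls, has nonzero imaginary residues along the wall circles, and has no $dc$ term.

Its zeroth Fourier mode in $a$ is $f(b)\,da$. The other modes have frequencies divisible by $n$ and decay exponentially away from the planes $b=b_i$. Thus, along an $a$-circle off these planes,

**(W)** *the integral of $\xi(\partial_a)$ is exactly $f(b)$, and $\xi(\partial_a)\to f(b)$ uniformly as $n\to\infty$.*

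If $f(b)\,da$ is invariant under the stabilizer of the sheet, in the sense of §0.3.3, choose the offsets symmetrically. Averaging then makes $\xi$ invariant and preserves these properties.

**The sheets.** The configuration consists of the following sheets and their images under $\Gamma$. Absolute values denote distances in $\mathbb R/\mathbb Z$.

1. The *central sheet* $S_0$ is $\{y=(0,0,d)\}$, with $0<d<\frac18$. Its stabilizer is trivial. Place the link in it.

2. For each vertical circle, add the other sheet through it. Call it a *cap*.

3. For $j=1,2$, list the horizontal $x_j$-circles so that their coordinates $x_{j+2}=h_k$ satisfy $0<h_1<h_2<\dots<\frac12$. The other sheet through the $k$-th circle is the *connector* $K_k$. It has type $j$ and lies in $y_j=0$. The rest of the construction is done for each $j$ separately, and I omit $j$ from the notation.

4. Choose $\frac12<e_1<e_2<\dots<\frac34$, and add the sheets
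$$P_k=\{y_j=0,\ y_{j+1}=\tfrac14,\ y_{j+2}=e_k\}.$$
They have type 0 and stabilizer $\langle\gamma_{j+2}\rangle$.

5. Choose $c\in(\frac14,\frac38)$, and choose $c_k$ slightly larger than $e_k$. On $K_k$, erect walls for $f_1\,dx_j$ and for $f_2\,dx_j$, where $f_1$ and $f_2$ are the indicator functions of
$$\{|y_{j+1}|>c\}\qquad\text{and}\qquad\{|y_{j+2}-\tfrac14|>c_k-\tfrac14\}.$$
Add the other sheet through each wall circle, and call it a cap.

6. Choose an interval with closure in $(h_k,\frac12)$ whose interior contains every $h_l$ with $l>k$. Let $f_3(x_{j+2})$ be $1$ on this interval, $-1$ on its negative, and $0$ elsewhere. On $P_k$, erect walls for $f_3\,dx_j$. Add the other sheet through each wall circle, and call it a *post* of $P_k$. Posts have type $j+1$ and lie in $y_{j+1}=\frac14$.

7. Let $f_4(y_{j+2})$ be $0$ on very small intervals about $\pm e_k$, and $1$ elsewhere. On each post of $P_k$, erect walls for $f_4\,dx_{j+1}$. Add the other sheet through each wall circle, and call it a cap.

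Each of the step forms is invariant under the stabilizer of its sheet. Choices are made once for each $\Gamma$-orbit and then transported.

**The rods.** By §0.3.1 and the independence of the parameters, two sheets meet only if they were constructed to meet or if they share a rational value of a coordinate. The rational values are $y_j\in\{0,\frac12\}$, on the orbits of $S_0$, $K_k$ and $P_k$, and $y_{j+1}=\pm\frac14$, on the orbits of $P_k$ and the posts.

Up to the action of $\Gamma$, the rods are therefore as follows. Each cap has one rod, which I declare active. The others are listed in the table. Its last column is the absolute value of the gap that the step forms would give.

| Rod | Label | Gap |
|---|---|---|
| $K_k\cap S_0$ | active | $0$ |
| $K_k\cap P_k$ | active | $0$ |
| a post of $P_k$, with $P_k$ | active | $0$ |
| $K_k\cap\gamma_{j+2}S_0$ | passive | $1$, from $f_1$ |
| $K_k\cap P_l$, $l>k$ | passive | $1$, from $f_2$ |
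| $K_l\cap P_k$, $l>k$ | passive | $1$, from $f_3$ |
| a post of $P_k$, with $P_l$, $l\ne k$ | passive | $1$, from $f_4$ |

To check the entries for $K_k$, use the coordinates $(y_{j+1},y_{j+2})$. The rod with $S_0$ is at $(0,d)$ for $j=1$ and at $(d,0)$ for $j=2$. The rod with $\gamma_{j+2}S_0$ is at $(\frac12,d)$ or $(\frac12-d,0)$, respectively. The rod with $P_l$ is at $(\frac14,e_l)$.

Whenever two sheets of nonzero type meet, one of them is a cap, and a cap meets sheets of only one type. So no three sheets pass through a point. The stabilizers are as required for admissibility, because the constant $x$-coordinates of the sheets of nonzero type are irrational, and $P_k$ meets no sheet of type $j+2$.

**Balancing.** Start with the wall forms on the $K_k$, the $P_k$ and the posts, and with zero on $S_0$.

On each post of $P_k$, add a form with the pole required by (B1) along its rod with $P_k$ and along the image of that rod. This form exists by §0.3.4. It can be pulled back from the 2-torus transverse to those rods, so it changes none of the gaps in the table. By (W), for large $n$, the rods in the table satisfy (B2) and (B3).

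The active rods that do not yet have a residue are those on $S_0$ and the rods $K_k\cap P_k$, together with their images. Give them nonzero real residues, invariantly, with sum zero on $S_0$. By §0.3.4, these are realized by exact forms, which do not affect (B2). If the residues are small enough, (B3) persists.

Finally, on each cap, take an invariant form with the required poles, and add a constant form so that (B2) holds along its rod. The configuration is now admissible. Let $L$ be the coassociative submanifold given by the Corollary.

**The fundamental group.** The blocks of $L$ are joined in the pattern of a tree, rooted at the block $T^4$ of $S_0$. In particular, $L$ is connected. I use two standard facts.

First, projecting a Kummer surface along a coordinate 2-torus gives an elliptic fibration over $S^2$, with a section and with simply connected singular fibres. The complement of some regular fibres therefore has the fundamental group of the punctured base. In particular, the complement of one fibre is simply connected.

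Second, replacing a neighbourhood $T\times D^2$ of a torus by a simply connected manifold has the effect of killing the image of $\pi_1(T)$.

Consequently, attaching a cap kills the loops of its torus. So does attaching a post together with its caps.

Let $W_k$ be the part of $L$ made of the block of $K_k$ and all the blocks beyond it. Its boundary is a 3-torus. I claim that $\pi_1(W_k)\cong\mathbb Z$, generated by the meridian on the boundary, and that the other two coordinate loops of the boundary are trivial in $W_k$.

The block of $K_k$, with the tori for $S_0$ and $P_k$ removed, is the complement of two fibres. Its group is $\mathbb Z$, generated by either meridian, and the loops in the fibres are trivial. The wall tori project to the curves $y_{j+1}=c$ and $y_{j+2}=c_k$ in the base. Neither curve separates the two punctures, since $f_1$ and $f_2$ vanish at both. So the caps on $K_k$ do not change this group.

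The block of $P_k$, with the torus for $K_k$ removed, is
$$S^1_{x_j}\times\Big(\big(S^1_{x_{j+1}}\times S^2\big)\smallsetminus\big(\{\mathrm{pt}\}\times C\big)\Big),$$
where $C\subset S^2$ is the circle $|x_{j+2}|=h_k$. Its group is $\mathbb Z\times(\mathbb Z*\mathbb Z)$. The first factor is generated by the $x_j$-loop. The free product is generated by the $x_{j+1}$-loops $l_+$ and $l_-$ on the two sides of $C$. The meridian is $l_+l_-^{-1}$, and the $\theta$-loop is trivial.

All the posts of $P_k$ lie on the side $|x_{j+2}|>h_k$, so they kill exactly $l_+$. Gluing to the block of $K_k$ then kills the $x_j$-loop and identifies the meridians. This proves the claim.

By van Kampen's theorem, attaching $W_k$ to the central block kills the $\theta$-loop and the longitude of the corresponding horizontal circle, and has no other effect. The caps on $S_0$ kill the vertical circles. Thus $\pi_1(L)$ is the group in (9). $\square$

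**Remark** (The role of the passive rods). A K3 surface attached along one fibre always kills the meridian. To keep a meridian as a generator, I used the blocks $T^2\times S^2$, in which the torus bounds. These blocks cannot leave the singular set of the orbifold, so the unwanted intersections cannot be removed by translation. The walls remove them. The two orderings, of the $e_k$ and of the $h_k$, ensure that no wall kills a meridian that is needed.

**Remark** (Dependence on the group). The manifold $M$ and the family $\tilde\phi_\delta$ are fixed, but how small $\delta$ must be depends on $G$. Any finite list of groups is realized for one metric. I do not know whether one metric realizes them all.

## 4. Exotic Smooth Structures

**Theorem 4.** *There is a constant $c>0$ with the following property. For every $m\ge8$ and all sufficiently small $\delta$, some class in $H_4(M;\mathbb Z)$ contains at least $(cm)^m$ embedded coassociative submanifolds of $(M,\tilde\phi_\delta)$, no two of which are diffeomorphic. All of them are homeomorphic to $E(14m-2)$ and have trivial $\Lambda^2_+$.*

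*Proof.* Let $S_0$ be a sheet of type 0. In it, take $m$ circles parallel to $x_1$ and $m$ circles parallel to $x_2$, all at different heights $x_3$. Their projections divide the $(x_1,x_2)$-torus into cells $(i,j)$, with $0\le i,j<m$.

Let $\mathcal E_0$ be the set of the $2m-1$ cells with $ij=0$, and let $\mathcal E$ be obtained from $\mathcal E_0$ by adding any $3m$ other cells. Add one $x_3$-circle over each cell of $\mathcal E$. This makes a link with $n=7m-1$ components. Let $Y$ be its exterior.

Choose all the position parameters to be linearly independent over $\mathbb Q$, together with 1. Add the other sheet through each circle, and take images under $\Gamma$. The only rods are the circles of the link and their images. Declare them active, and give them nonzero real residues with sum zero on $S_0$. By §0.3.4, this configuration is admissible. The Corollary gives a coassociative submanifold
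$$L_{\mathcal E}\cong(Y\times S^1)\ \cup\ n\text{ copies of }(\mathrm{K3}\smallsetminus T^2\times D^2).$$

**The homeomorphism type and the homology class.** The caps kill all four coordinate loops, so $L_{\mathcal E}$ is simply connected. Its Euler characteristic is $24n$ and its signature is $-16n$. The spin structure of a Kummer surface is the translation-invariant one near a flat torus, so it matches the translation-invariant spin structure of $T^4$. Thus $L_{\mathcal E}$ is spin.

By Freedman's theorem [Fr], $L_{\mathcal E}$ is homeomorphic to $E(2n)$. Since it is spin and $2\chi+3\sigma=0$, the bundle $\Lambda^2_+$ is trivial.

In $M$, the manifold $L_{\mathcal E}$ is homologous to the sum of its blocks. The K3 blocks of a given type belong to a connected family, parametrized by the complement of finitely many circles in $T^3$. The number of blocks of each type does not depend on $\mathcal E$, so neither does the homology class.

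**The Seiberg–Witten invariant.** Map $H_1(Y)$ to $H_2(L_{\mathcal E})$ by $h\mapsto h\times S^1$. Every surface in $(Y,\partial Y)$ can be closed up in the simply connected caps. So every homomorphism $H_1(Y)\to\mathbb Z$ extends to $H_2(L_{\mathcal E})$. Let $a$ be an extension of $[dx_1+dx_2+dx_3]$. It takes the value 1 on the longitude $l_R$ of each component $R$ of the link.

I need three known results.

* The Seiberg–Witten polynomial is the product of the relative polynomials of the pieces when a manifold is cut along 3-tori on each of which some real 2-dimensional cohomology class is nonzero [Ta]. The class $a$ serves here.
* The relative polynomial of $Y\times S^1$ is the symmetrized Alexander polynomial $\Delta_Y$, with its variables squared [MeT].
* The relative polynomial of a K3 surface with a fibre $T$ removed is $T-T^{-1}$ [FS, Ta].

As in [McT], these give
$$SW(L_{\mathcal E})=\pm\,\Delta_Y(h^2)\prod_R\big(l_R-l_R^{-1}\big)\ \in\ \mathbb Z[H_2(L_{\mathcal E})].\tag{10}$$

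Let $\mathcal D$ be the set of nonzero classes $h\in H_2(L_{\mathcal E})$ such that $h-h^{-1}$ divides this polynomial. Diffeomorphisms preserve $\mathcal D$, and by (10) it contains every $l_R$. I claim that $|\mathcal D|\le8n$.

The map $x_1+x_2+x_3$ fibres $Y$ over the circle, with fibre an $n$-punctured torus. By the formula for the torsion of a mapping torus, the specialization of $\Delta_Y$ under $a$ is a nonzero Laurent polynomial of breadth $n$. So the specialization of (10) is nonzero and has breadth $4n$.

Write $h\in\mathcal D$ as $k$ times a primitive class $h_0$, with $k>0$. Then the cyclotomic polynomial $\Phi_{2k}(h_0)$ is an irreducible factor of (10), and different pairs $\pm h$ give different factors. Also $a(h)\ne0$, since otherwise (10) would specialize to zero. Each of these factors therefore contributes at least 1 to the breadth, which proves the claim.

**Counting.** For any cell $(i,j)$, whether or not it lies in $\mathcal E$, let $l_{ij}$ be the class of an $x_3$-circle in $Y$ over that cell. Moving across a horizontal circle changes this class by the meridian of that circle. Hence, written additively,
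$$l_{ij}=l_{i0}+l_{0j}-l_{00}.\tag{11}$$
The only relations among the meridians are that those in each of the three directions sum to zero. So the $m^2$ classes $l_{ij}$ are distinct modulo torsion in $H_1(Y)$, and hence distinct in $H_2(L_{\mathcal E})$.

Fix a smooth manifold $Z$, and suppose that $L_{\mathcal E}$ is diffeomorphic to $Z$. There are at most $(8n)^{2m}$ possibilities for the images in $\mathcal D(Z)$ of the classes $l_{ij}$ with $(i,j)\in\mathcal E_0$. By (11), each possibility determines the images of all the $l_{ij}$. At most $8n$ of these lie in $\mathcal D(Z)$, and $\mathcal E$ is a subset of the corresponding cells. So at most $(8n)^{2m}\,2^{8n}$ sets $\mathcal E$ give the manifold $Z$.

For $m\ge8$, the number of sets $\mathcal E$ is
$$\binom{(m-1)^2}{3m}\ge\Big(\frac m4\Big)^{3m}.$$
The number of diffeomorphism types is therefore at least $(cm)^m$ for an absolute constant $c>0$. There are finitely many $\mathcal E$, so all of them are realized for every sufficiently small $\delta$. $\square$

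**Remark** (Moduli). By McLean's theorem [Mc], each $L_{\mathcal E}$ lies in a smooth moduli space of dimension $b^+=4n-1$. Theorem 4 shows that the moduli space of embedded coassociative submanifolds in one homology class can have at least $(cm)^m$ components, while the volume of the class grows only linearly in $m$.
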